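\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\def\proof{\noindent{\it Proof.}\;}
\def\qed{\hfill$\square$\medskip}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\OO{\mathbb O}
\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cM{\mathcal M}
\def\Sq{{\rm Sq}}\def\pt{{\rm pt}}\def\s{\sigma}

\begin{document}

\title{Liouville fillings and cones over Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the link of the cone over an irreducible compact Hermitian
symmetric space, in its minimal embedding, has a Liouville filling only when
that space is a projective space or a quadric. No assumption is made on the
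topology of the filling. The main obstruction is a divisibility property of the
eigenvalues of quantum multiplication.
\end{abstract}

\section{Introduction}

The link of a smoothable isolated singularity is Stein fillable. One would like
to know how much of the rigidity of a singularity survives when smoothings are
replaced by arbitrary exact symplectic fillings. For quotient singularities the
question goes back to Eliashberg's conjecture that $\RR\PP^{2n-1}$ has no exact
filling for $n\ge 3$ (see \cite{Z1,GN,Z2}).

We answer it here for another classical family, the cones over Grassmannians and
the other Hermitian symmetric spaces. Let $X=G/P$ be a rational homogeneous
space of Picard number one and complex dimension $N$. Let $\cO(1)$ be the ample
generator of its Picard group, let $H=c_1(\cO(1))$, and write $c_1(X)=rH$. The
link of the affine cone over $X$ is the unit circle bundle $Y_X$ of $\cO(-1)$.
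Its contact structure is defined by a connection form whose curvature is the
invariant K\"ahler form $\omega$ of class $H$. For the Grassmannian $G(k,n)$ we
get $Y_X=SU(n)/(SU(k)\times SU(n-k))$.

The disc bundle of $\cO(-1)$ is a strong symplectic filling of $Y_X$. A strong
filling is called {\it Liouville}, or exact, if the Liouville form given near
the boundary extends to a global primitive of the symplectic form. It is called
{\it aspherical} if all spheres in it have zero symplectic area. Stein fillings
are Liouville, and Liouville fillings are aspherical.

\begin{theo}[Fillability]\label{main}
For an irreducible compact Hermitian symmetric space $X$, the following are
equivalent:
\begin{enumerate}
\item $Y_X$ has an aspherical filling;
\item $Y_X$ has a Liouville filling;
\item $X$ is a projective space or a quadric.
\end{enumerate}
\end{theo}

In the last case $Y_X$ bounds a ball or the Milnor fibre of a node, so the content
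of the theorem is that (1) implies (3). Its algebraic counterpart is that the
other Hermitian symmetric spaces are never ample divisors. This is due to Fujita
for Grassmannians \cite{Fu}, and follows in general from Watanabe's
classification \cite{Wa}. Obstructions to Stein fillings of circle bundles are
given in \cite{PP,KO,Ob}. A Stein domain has the homotopy type of a complex of
half its dimension, but a Liouville domain need not. The obstructions to exact
fillings in \cite{Z1,GN,Z2} concern finite quotients of spheres, whereas $Y_X$
is $2$-connected. To our knowledge, the existence of a Liouville filling was
undecided already for $X=G(2,5)$.

We cap off a filling and count holomorphic spheres in the resulting closed
manifold. This method goes back to Eliashberg, Floer and McDuff \cite{Mc2}; see
\cite{OV,BGZ,GN,Z3} for later uses. The new point is that spheres of all degrees,
taken together, impose arithmetic conditions on the quantum cohomology of $X$.
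Let $QH(X)$ be the small quantum cohomology ring over $\ZZ$, specialized at
$q=1$. A {\it character} is a ring homomorphism $\chi:QH(X)\to\CC$; its values
are algebraic integers. We say that a class has {\it degree} $j$ if it lies in
$H^{2j}$, and we denote by $\varphi_X(\gamma)$ the coefficient of $q$ in the
quantum product $H*\gamma$.

\begin{theo}\label{intro-div}
Let $X=G/P$ have Picard number one, with $H^*(X;\QQ)$ generated in degrees less
than $r$. Suppose that $Y_X$ has an aspherical filling. Let $u$ be a class of
degree $j$, with $0<j<r$, in the subring of $H^*(X;\ZZ)$ generated by $H$ and
the image of $\varphi_X$. Then, for every character $\chi$,
$$\chi(H)^j\quad\mbox{divides}\quad\chi(u)^{r+1}$$
in the ring of algebraic integers.
\end{theo}

A case by case analysis shows that this condition almost always fails. For the
Lagrangian Grassmannian $LG(4,8)$ we have to apply it to one more class, which we
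obtain from $K$-theory. For $G(2,n)$ with $n$ odd, and for the spinor variety of
dimension ten, $H$ is a unit and the condition is empty. These two cases are
excluded with Steenrod squares.

\section{Lines in a capped filling}

In this section and the next one, $X$ is any rational homogeneous space of
Picard number one. In particular $r\ge 2$.

\begin{defi}
An {\rm extension} of $X$ is a closed connected symplectic manifold $(Z,\Omega)$,
with a symplectic embedding $i:(X,\omega)\to(Z,\Omega)$ whose normal bundle is
$\cO(1)$, such that $\Omega$ takes integral values on $\pi_2(Z)$.
\end{defi}

\begin{lemm}\label{cap}
If $Y_X$ has an aspherical filling, then $X$ has an extension.
\end{lemm}

\proof Let $W$ be the filling, which we may take connected. Normalize the
connection form $\alpha$ so that the fibres have period one and $d\alpha$ is the
pull-back of $\omega$. After attaching a piece of the symplectization and
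rescaling, $W$ has a collar $((1-\epsilon,1]\times Y_X,d(t\alpha))$. Collapsing
the fibres in the boundary \cite{Le} gives a closed symplectic manifold
$(Z,\Omega)$, which contains $(X,\omega)$ with normal bundle $\cO(1)$.

The homotopy sequence of $Y_X\to X$ shows that $Y_X$ is $2$-connected. Up to
homotopy, $Z$ is therefore obtained from $W\vee X$ by attaching cells of
dimension at least four. So every sphere in $Z$ is homologous to the sum of a
sphere in $W$ and a sphere in $X$, and its area is an integer. \qed

From now on we fix an extension $Z$. We write $i_!$ for the Gysin map. The class
$i_!1\in H^2(Z;\ZZ)$ restricts to $H$ on $X$, and we denote it by $H$ as well. By
the symplectic neighbourhood theorem, there is a compatible almost complex
structure $J_0$ on $Z$ which is, near $X$, the complex structure of the total
space of $\cO(1)$. We will use the following facts.
\begin{enumerate}
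\item[(a)] If $f:\PP^1\to Z$ is $J_0$-holomorphic and its image is not contained
in $X$, then $f^{-1}(X)$ has at most $H\cdot[f]$ points.
\item[(b)] If $f:\PP^1\to X$ is holomorphic of degree $d$, its linearized
Cauchy--Riemann operator in $Z$ is the Dolbeault operator of
$f^*TX\oplus\cO(d)$. This operator is onto, since $TX$ is globally generated.
Evaluation at $d+1$ distinct points is a complex linear isomorphism from
$H^0(\cO(d))$ to $\CC^{d+1}$.
\item[(c)] Consider the incidence conditions that define a Gromov--Witten
invariant. Suppose that every $J_0$-holomorphic stable map satisfying them has
irreducible domain, is regular, and satisfies them transversally. Then there are
finitely many such maps, and their signed count is the invariant.
\end{enumerate}
The first is positivity of intersections. The last follows from Gromov
compactness and the implicit function theorem, which match these maps with the
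solutions for a small generic perturbation of $J_0$. We will only use invariants
of a class of minimal area, or of a monotone manifold, as constructed in
\cite[Chapter 7]{MS}.

The identities that we prove by counting are multilinear. By Thom's theorem we
may thus assume that all the classes involved are dual to closed oriented
submanifolds. A connected compact group acts transitively on $X$. By Sard's
theorem, a product of general translates of submanifolds of $X$ is transverse to
any given evaluation map. We refer to this as {\it general position}.

\medskip
Let $A\in H_2(Z;\ZZ)$ be the class of a line in $X$. It has area one and
$c_1(Z)\cdot A=r+1$. Since areas of spheres are integers, holomorphic spheres of
class $A$ are simple and cannot break. For a generic compatible almost complex
structure they form, modulo reparametrization, a closed oriented manifold $\cM$
of real dimension $2(N+r-1)$. Let $\pi:\cC\to\cM$ be the universal $S^2$-bundle
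and $e:\cC\to Z$ the evaluation map. The operator
$$\varphi=e_!\,\pi^*\pi_!\,e^*$$
acts on the cohomology of $Z$ with any coefficients, and lowers the degree by
$r$. The number $\int_Z\varphi(v)\cup v'$ is the two-point invariant of $v$ and
$v'$ in class $A$. Similarly, by the divisor axiom,
$\int_X\varphi_X(\gamma)\cup\gamma'$ is the two-point invariant of lines in $X$.

\begin{prop}\label{lift}
For all $\gamma\in H^*(X;\ZZ)$ we have $i^*\varphi(i_!\gamma)=\varphi_X(\gamma)$.
\end{prop}

\proof Since $H^*(X;\ZZ)$ is torsion free, it is enough to show that the
invariant of $i_!\gamma$ and $i_!\gamma'$ in $Z$ equals that of $\gamma$ and
$\gamma'$ in $X$, when the degrees of $\gamma$ and $\gamma'$ add up to $N+r-1$.
As this exceeds $N$, representatives $\Gamma,\Gamma'\subset X$ in general
position are disjoint. A $J_0$-holomorphic sphere of class $A$ that meets both of
them meets $X$ twice, so it lies in $X$ by (a). By (b) it is a transverse
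solution in $Z$, with the same sign as in $X$. We conclude by (c). \qed

We denote by $E\subset H^*(X;\ZZ)$ the image of $i^*$. It is a subring for the
cup product, and it contains $H$ and the image of $\varphi_X$. The following
refinement will only be needed for $LG(4,8)$.

\begin{lemm}\label{K}
For every homogeneous $\gamma\in H^*(X;\ZZ)$ there is a class $\kappa$ in the
topological $K$-group $K(Z)$ such that ${\rm ch}(i^*\kappa)$ equals
$\varphi_X(\gamma)$ plus terms of higher degree.
\end{lemm}

\proof The tangent bundle of $\cM$, plus the complex vector bundle of
infinitesimal reparametrizations, is the index bundle of a family of real
Cauchy--Riemann operators. Deforming these operators to their complex linear
parts gives $\cM$ a stable almost complex structure inducing its orientation
\cite{Mc1}. Hence $i$, $\pi$ and $e$ have Gysin maps in $K$-theory.

The class $\gamma$ is the leading term of the Chern character of a combination
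of structure sheaves of Schubert varieties. Apply $e_!\pi^*\pi_!e^*i_!$ to this
combination. By the differentiable Riemann--Roch theorem \cite{AH}, the Chern
character of the result is $\varphi(i_!\gamma)$ plus terms of higher degree. Now
use Proposition \ref{lift}. \qed

We also obtain a weak substitute for the Lefschetz hyperplane theorem. The proof
is a topological form of the divisor relations of \cite{LP} in degree one.

\begin{prop}\label{inj}
\begin{enumerate}
\item The map $i^*:H^2(Z;\RR)\to H^2(X;\RR)$ is injective.
\item Suppose that some $a\in H^*(X;\ZZ)$ of degree $r-1$ satisfies $H\cup a=0$
and $\varphi_X(a)=1$. Then $i^*:H^{2j}(Z;\ZZ/2)\to H^{2j}(X;\ZZ/2)$ is injective
for $j<r$.
\end{enumerate}
\end{prop}

\proof The class $\xi=e^*H$ has degree one on the fibres of $\pi$. So $H^*(\cC)$
is a free $H^*(\cM)$-module with basis $1,\xi$, and $\pi_!$ takes the coefficient
of $\xi$.

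(1) The lines through a point of $X$ sweep out a cone of dimension $r-1$.
Therefore $\varphi_X(H^{r-1})$ is a positive integer. If $v=i_!(H^{r-1})$, then
$\varphi(v)\in H^0(Z)$ is the same integer, by Proposition \ref{lift}. Let
$D\in H^2(Z;\RR)$ satisfy $i^*D=0$. Then $v\cup D=0$. Moreover $D\cdot A=0$, so
that $e^*D$ comes from $\cM$. The projection formula gives
$\varphi(v)\cup D=\varphi(v\cup D)=0$, hence $D=0$.

(2) Let $u\in H^{2j}(Z;\ZZ/2)$ satisfy $i^*u=0$, and let $v=i_!a$. We have
$H\cup u=i_!i^*u=0$ and $H\cup v=i_!(H\cup a)=0$. Write $\xi^2=c\xi+c'$ and
$e^*u=\beta_0+\beta\xi$, with coefficients in $H^*(\cM)$. The equation
$\xi\cup e^*u=0$ gives $\beta_0=-\beta c$. The same applies to $v$, so that
$$e^*u=\beta(\xi-c),\qquad e^*v=\beta'(\xi-c),$$
where $\beta=\pi_!e^*u$ and $\beta'=\pi_!e^*v$. Thus $\beta'e^*u=\beta e^*v$, and
applying $e_!$ we get
$$\varphi(v)\cup u=\varphi(u)\cup v.$$
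Here $\varphi(v)=1$ by Proposition \ref{lift}, while $\varphi(u)$ has negative
degree. So $u=0$. \qed

\section{Divisibility in quantum cohomology}

By Proposition \ref{inj}, we have $[\Omega]=H$ and $c_1(Z)=(r+1)H$ in
$H^2(Z;\RR)$. In particular $Z$ is monotone, and its quantum product is defined
over $\ZZ$ \cite[Chapter 11]{MS}. We let $QH(Z)$ be the even integral cohomology
of $Z$ modulo torsion, with the quantum product at $q=1$. This is a commutative
ring, finitely generated as a $\ZZ$-module. Quantum products of total degree at
most $r$ coincide with cup products. In this section all powers are quantum
powers.

Write $\langle v\rangle_Z=\int_Zv$. If the degrees of $v_1,\dots,v_s$ add up to
$N+1+(r+1)d$, then $\langle v_1*\cdots*v_s\rangle_Z$ is the invariant counting
maps $\PP^1\to Z$ of degree $d$ that send $s$ {\it fixed} distinct points to
cycles dual to $v_1,\dots,v_s$. This is the splitting axiom for invariants with
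fixed marked points \cite[Chapters 7 and 11]{MS}. The same holds on $X$, with
total degree $N+rd$. The bilinear form
$\langle\gamma*\gamma'\rangle_X$ is the Poincar\'e pairing, so it is unimodular.

The next formula is an elementary relative of the quantum Lefschetz principle
\cite{Gi}. It does not require $Z$ to be algebraic.

\begin{prop}\label{compare}
Let $d\ge0$. Consider classes $\gamma_0,\dots,\gamma_d$ on $X$ and
$u_1,\dots,u_m$ on $Z$, each of degree less than $r$, whose degrees add up to
$N+rd$. Then
$$\langle i_!\gamma_0*\cdots*i_!\gamma_d*u_1*\cdots*u_m\rangle_Z=
\langle\gamma_0*\cdots*\gamma_d*i^*u_1*\cdots*i^*u_m\rangle_X.$$
\end{prop}

\proof Both sides count maps of degree $d$. Fix distinct points
$z_0,\dots,z_d,w_1,\dots,w_m$ of $\PP^1$. Represent $\gamma_k$ by a submanifold
$\Gamma_k\subset X$, and $u_l$ by a submanifold $U_l\subset Z$ transverse to $X$.
Holomorphic maps $\PP^1\to X$ of degree $d'$ form a complex manifold of dimension
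$N+rd'$. We put the $\Gamma_k$ and the $U_l\cap X$ in general position with
respect to its evaluation maps, for all $d'\le d$ and all subsets of the marked
points. This is possible because isotopies of $X$ extend to $Z$.

Consider a $J_0$-holomorphic stable map of degree $d$ that satisfies the
conditions in $Z$. It consists of a parametrized component $f:\PP^1\to Z$, of
some degree $d'\le d$, and of trees of bubbles, each of positive degree. A
condition can fail for $f$ itself only if a tree is attached at the corresponding
point. Since the points are distinct, $f$ satisfies all the conditions but at
most $d-d'$ of them.

In particular $f$ sends at least $d'+1$ of the points $z_k$ to $X$. By (a), its
image lies in $X$. The conditions that it satisfies have total complex
codimension at least
$$N+rd-(r-1)(d-d')=N+rd'+(d-d').$$
By general position $d'=d$, and there are no bubbles.

The solutions are thus the same in $Z$ as in $X$. At each of them, by (b), the
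linearization of the conditions in $Z$ is block triangular. One diagonal block is
the linearization in $X$, and the other is the isomorphism
$H^0(\cO(d))\to\CC^{d+1}$ given by evaluation at $z_0,\dots,z_d$. So the solution
is transverse in $Z$, with the same sign as in $X$, and (c) applies. \qed

Together with Lemma \ref{cap} and Proposition \ref{lift}, the following statement
implies Theorem \ref{intro-div}.

\begin{theo}\label{div}
Suppose that $H^*(X;\QQ)$ is generated in degrees less than $r$. If $u\in E$ has
degree $j$ with $0<j<r$, then $\chi(H)^j$ divides $\chi(u)^{r+1}$ for every
character $\chi$.
\end{theo}

\proof Choose $\tilde u$ of degree $j$ with $i^*\tilde u=u$, and define in
$QH(Z)$
$$B=H^j*\tilde u^{\,r},\qquad C=H^{r+1}.$$
We claim that there is an integer $t_0$ such that, for every $P\in\ZZ[x,y]$,
\begin{equation}\label{transfer}
P(B,C)=0\ \mbox{ in }QH(Z)\quad\Longrightarrow\quad
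u^{rt_0}*P(u^r,H^r)=0\ \mbox{ in }QH(X).
\end{equation}

By induction on the degree, $QH(X)\otimes\QQ$ is spanned by finitely many
products $g=\gamma_1*\cdots*\gamma_s$ of classes of degree less than $r$. If the
total degree of $g$ is not congruent to $N$ modulo $r$, then $g$ pairs trivially
with every polynomial in $u^r$ and $H^r$. Otherwise write this degree as
$N+rd_0$, with $d_0\in\ZZ$. Choose $t_0\ge0$ such that $d_0+jt_0\ge s$ for all
these products.

Given $t,t'\ge0$, apply Proposition \ref{compare} with $d=d_0+j(t_0+t)+t'$. On
$X$ we take $\gamma_1,\dots,\gamma_s$ and $d+1-s$ copies of $1$. On $Z$ we take
$r(t_0+t)$ copies of $\tilde u$ and $rt'$ copies of $H$. Since $i_!1=H$, we get
$$\langle g*u^{rt_0}*(u^r)^t*(H^r)^{t'}\rangle_X=
\langle\tilde g*B^t*C^{t'}\rangle_Z,$$
where
$\tilde g=i_!\gamma_1*\cdots*i_!\gamma_s*H^{d_0+jt_0+1-s}*\tilde u^{\,rt_0}$ does
not depend on $t$ and $t'$. The claim follows by linearity, because the pairing on
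$X$ is nondegenerate.

Now $B^{r+1}=C^j*w$, where $w=\tilde u^{\,r(r+1)}$. As $QH(Z)$ is a finitely
generated $\ZZ$-module, $w$ is a root of a monic polynomial
$\sum_{l=0}^Df_lT^l$ with integer coefficients. Hence (\ref{transfer}) applies to
$$P(x,y)=\sum_{l=0}^Df_l\,x^{(r+1)l}\,y^{j(D-l)}.$$
There is nothing to prove if $\chi(u)=0$. Otherwise $P(\chi(u)^r,\chi(H)^r)=0$.
This shows first that $\chi(H)\ne0$, and then that the $r$-th power of
$\chi(u)^{r+1}/\chi(H)^j$ is an algebraic integer. So is the quotient itself.
\qed

\begin{coro}\label{unit}
Under the same hypothesis, suppose that some class $u\in E$ of degree $j$, with
$0<j<r$, is a unit of $QH(X)$. Then $H$ is a unit of $QH(X)$.
\end{coro}

\proof Each $\chi(u)$ is an algebraic unit, hence so is each $\chi(H)$. The
latter are the eigenvalues of multiplication by $H$, whose determinant is
therefore $\pm1$. \qed

When $H$ is a unit we will use another consequence of Proposition \ref{compare}.

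\begin{lemm}\label{two}
Let $u_1,\dots,u_m\in H^*(Z;\ZZ)$ be classes of degree less than $r$ whose
restrictions generate $H^*(X;\ZZ)$. Let $F$ be an integral polynomial, homogeneous
of degree $r$ for these degrees. If the cup product $F(u_1,\dots,u_m)$ vanishes
in $H^*(Z;\ZZ/2)$, then the quantum product $F(i^*u_1,\dots,i^*u_m)$ belongs to
$2\,QH(X)$.
\end{lemm}

\proof The class $F(u)$ is divisible by two in $H^*(Z;\ZZ)$, and in degree $r$ it
makes no difference to compute it in $QH(Z)$. Let $g$ be a monomial. The integer
$\langle F(i^*u)*g(i^*u)\rangle_X$ either vanishes for degree reasons, or equals
$\langle H^{d+1}*F(u)*g(u)\rangle_Z$ for some $d\ge0$. So it is even. The classes
$g(i^*u)$ span $QH(X)$ over $\ZZ$, and the pairing is unimodular. \qed

\section{Hermitian symmetric spaces}

The irreducible compact Hermitian symmetric spaces which are neither projective
spaces nor quadrics are listed below. The last column bounds the degrees of a set
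of generators of $H^*(X;\QQ)$. In the two exceptional cases the bound comes from
Borel's presentation by invariants of the Weyl groups of types $D_5$ and $E_6$.
It is always less than $r$, so that Theorem \ref{div} applies.

$$\begin{array}{ccccc}
X & & N & r & \mbox{generators}\\[2mm]
G(k,n) & 2\le k\le n/2,\ n\ge5 & k(n-k) & n & \le k\\
LG(n,2n) & n\ge3 & n(n+1)/2 & n+1 & \le n\\
OG(n+1,2n+2) & n\ge4 & n(n+1)/2 & 2n & \le n\\
\OO\PP^2 & & 16 & 12 & \le8\\
E_7/P_7 & & 27 & 18 & \le12
\end{array}$$

By Lemma \ref{cap}, Theorem \ref{main} is a consequence of the next statement.

\begin{theo}\label{noext}
None of these spaces has an extension.
\end{theo}

In each case we suppose that an extension $Z$ exists and derive a contradiction.
Note that $QH(X)$ is graded by $\ZZ/r$, with $H$ in degree one. If $H$ is
invertible in $QH(X)\otimes\CC$, all the graded pieces have the same rank, and
therefore
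\begin{equation}\label{rank}
r\ \mbox{ divides the rank of }\ H^*(X).
\end{equation}

\subsection{Grassmannians}

Let $X=G(k,n)$. The Schubert classes $\s_\lambda$ are indexed by the partitions
with at most $k$ parts, each at most $n-k$. By the quantum Pieri rule \cite{Be},
we have $\s_{n-k}*\s_{(1^k)}=q$ and
$$\varphi_X(\s_\lambda)=\left\{\begin{array}{ll}
\s_{(\lambda_2-1,\dots,\lambda_k-1)} & \mbox{if }\lambda_1=n-k\mbox{ and }\lambda_k\ge1,\\
0 & \mbox{otherwise.}\end{array}\right.$$
So $E$ contains $\s_\mu$ whenever $\mu$ fits in a $(k-1)\times(n-k-1)$ rectangle.
If $k<n-k$, this includes the ring generators $\s_1,\dots,\s_k$. If $k=n-k$, then
$k\ge3$, and $\s_k=\s_1\cup\s_{k-1}-\s_{(k-1,1)}$ again lies in $E$. In both cases
$E=H^*(X;\ZZ)$. Corollary \ref{unit}, applied to $\s_{n-k}$, shows that $H$ is a
unit.

\begin{lemm}
If $H$ is a unit of $QH(G(k,n))$, with $2\le k\le n/2$, then $k=2$ and $n$ is odd.
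\end{lemm}

\proof Index the Schubert classes by the $k$-element subsets of $\ZZ/n$. The
matrix $M$ of multiplication by $H$ sends a subset to the sum of the subsets
obtained by moving one element one step forward to an empty place. Its transpose
$M^T$ moves one element backward.

These two matrices commute. This reflects the involution of the quantum
cohomology ring studied in \cite{Po,CMP}, and is easily checked directly. Indeed,
the diagonal entries of both $MM^T$ and $M^TM$ count the cyclic blocks of a subset,
and a forward move and a backward move of different elements can be made in
either order.

Since $\det M=\pm1$, the matrix $U=M^{-1}M^T$ is integral, and by the commutation
it is orthogonal. It is thus a signed permutation matrix, as in the classical
argument for units of integral group rings. Every column of $M^T=MU$ is then a
column of $M$, up to sign.

The column of $M^T$ indexed by a cyclic interval has a single nonzero entry. The
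columns of $M$ with a single nonzero entry are those indexed by cyclic intervals.
As cyclic words, the subsets indexing these entries are respectively
$$1\,0\,1^{k-1}\,0^{n-k-1}\qquad\mbox{and}\qquad 1^{k-1}\,0\,1\,0^{n-k-1}.$$
If $k\ge3$, each word has exactly one isolated zero. It follows an isolated one in
the first word but not in the second, so the words differ. Hence $k=2$. By
(\ref{rank}), $n$ divides $n(n-1)/2$, so $n$ is odd. \qed

It remains to treat $X=G(2,n)$ with $n\ge5$ odd. By the classical Pieri rule, the
class
$$a=\sum_{l=1}^{(n-1)/2}(-1)^{l-1}\s_{(n-1-l,\,l)}$$
satisfies $H\cup a=0$. Moreover $\varphi_X(a)=1$. By Proposition \ref{inj}, $i^*$
is injective modulo two in degrees less than $n$.

Choose $c\in H^4(Z;\ZZ)$ with $i^*c=\s_{(1,1)}$. Define polynomials $h_j$ in $H$
and $c$ by $h_0=1$, $h_1=H$ and $h_{j+1}=Hh_j-ch_{j-1}$. The relations
$$h_{n-1}=0,\qquad \Sq^2c=H\cup c$$
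hold after restriction to $X$, hence they hold in $H^*(Z;\ZZ/2)$. Write formally
$H=x+y$ and $c=xy$, so that $h_j=\sum_lx^ly^{j-l}$. Then $\Sq^2$ acts on
polynomials in $H$ and $c$ as the derivation $x^2\partial_x+y^2\partial_y$, which
gives
$$\Sq^2h_j=(j+1)h_{j+1}-H\cup h_j.$$
Taking $j=n-1$, we find that $h_n=0$ in $H^*(Z;\ZZ/2)$. On the other hand, in
$QH(X)$ the polynomial $h_n$ takes the value $-\s_{(1,1)}*\s_{n-2}=-1$. This
contradicts Lemma \ref{two}.

\subsection{Lagrangian Grassmannians}

Let $X=LG(n,2n)$, so that $r=n+1\ge4$. The Schubert classes are indexed by the
strict partitions with parts at most $n$. By \cite{KT1}, the quantum cohomology
ring is generated by $\s_1,\dots,\s_n$ and $q$, with the relations
$$\s_j^2+2\sum_{l=1}^{n-j}(-1)^l\s_{j+l}\s_{j-l}=(-1)^{n-j}q\,\s_{2j-n-1},
\qquad1\le j\le n,$$
where $\s_0=1$ and classes of negative index vanish. Moreover
$\varphi_X(\s_{(n,\mu)})=\s_\mu$. So the image of $\varphi_X$ contains all the
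$\s_\mu$ with $\mu_1<n$.

Let $\zeta=\exp(\pi\sqrt{-1}/r)$ and $x=(t,t\zeta,\dots,t\zeta^{r-1})$, where $t$
is chosen so that the product of the entries is $1/2$. Write $e_j$ for the
elementary symmetric functions, and $x^2$, $x^{-1}$ for the entrywise powers. We
have $e_j(x^2)=0$ for $1\le j\le n$. These equations are precisely the relations
above for $\s_j=e_j(x)$ and $q=1$, so they define a character $\chi$. Using
$e_1^2=2e_2$ for $x^{-1}$, and $e_{r-j}(x)=\frac12e_j(x^{-1})$, we get
$$\chi(H)=\frac{2t}{1-\zeta},\qquad\chi(\s_n)=\frac{1}{t(1-\zeta^{-1})},
\qquad\chi(\s_{n-1})=\chi(\s_n)^2.$$

Let $\nu$ be a valuation on $\overline\QQ$ with $\nu(2)=1$. Then $\nu(t)=-1/r$.
The number $\delta=\nu(1-\zeta)$ equals $1/r$ if $r$ is a power of two, and
vanishes otherwise. Thus
\begin{equation}\label{val}
\nu(\chi(H))=1-\frac1r-\delta,\qquad\nu(\chi(\s_n))=\frac1r-\delta.
\end{equation}
Theorem \ref{div}, applied to $\s_{n-1}$, gives
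$$2(r+1)\Big(\frac1r-\delta\Big)\ge(r-2)\Big(1-\frac1r-\delta\Big).$$
If $r$ is a power of two, the left hand side is zero and the right hand side is
positive. Otherwise the inequality reads $r\le5$. We are left with $n=4$.

\begin{lemm}
For any extension of $LG(4,8)$, the class $\s_4$ belongs to $E$.
\end{lemm}

\proof The group $H^8(X;\ZZ)$ has basis $\s_4,\s_{(3,1)}$. The ring $E$ contains
$\s_{(3,1)}$ and $H\cup\s_3=2\s_4+\s_{(3,1)}$, so it contains $2H^8(X;\ZZ)$.

The structure sheaves of the Schubert varieties form a basis of $K(X)$. Hence the
leading term of the Chern character of any element of $K(X)$ is an integral
class. All integral classes of degree at most three lie in the image of
$\varphi_X$. Let $S$ be the tautological bundle. Applying Lemma \ref{K}
successively in degrees $0,1,2,3$, we can write
$$[S^*]=i^*\kappa+\eta,$$
where $\kappa\in K(Z)$ and ${\rm ch}(\eta)$ has no term of degree less than four.
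Then $c_1(\eta)=c_2(\eta)=c_3(\eta)=0$, and $c_4(\eta)=-6\,{\rm ch}_4(\eta)$ is
divisible by two. So $\s_4=c_4(S^*)=i^*c_4(\kappa)+c_4(\eta)$ lies in $E$. \qed

We can now apply Theorem \ref{div} to $\s_4$. By (\ref{val}) it gives
$6\cdot\frac15\ge4\cdot\frac45$, which is false.

\subsection{Spinor varieties}

Let $X=OG(n+1,2n+2)$, with $n\ge4$. The Schubert classes are indexed by the same
strict partitions. By \cite{KT2}, the quantum cohomology ring is generated by
$\s_1,\dots,\s_n$ and $q$, with the relations $\s_n^2=q$ and
$$\s_j^2+2\sum_{l=1}^{j-1}(-1)^l\s_{j+l}\s_{j-l}+(-1)^j\s_{2j}=0,\qquad1\le j<n,$$
where $\s_l=0$ for $l>n$. Moreover $\varphi_X(\s_{(n,n-1,\mu)})=\s_\mu$, and
$\varphi_X$ kills the other Schubert classes. So $E$ contains all the $\s_\mu$
with $\mu_1\le n-2$. The classical Giambelli formula gives
$$\s_{(n-2,1)}=\s_{n-2}\s_1-\s_{n-1},\qquad
\s_{(n-2,2)}=\s_{n-2}\s_2-2\s_{n-1}\s_1+\s_n,$$
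where $\s_{(2,2)}=0$ if $n=4$. Hence $E=H^*(X;\ZZ)$. Corollary \ref{unit},
applied to $\s_n$, shows that $H$ is a unit. There are three cases.

\medskip\noindent{\sc First case}: $n$ is not a power of two. Choose $s$ with
$2^s<n<2^{s+1}$. Modulo two we have $\s_j^2=\s_{2j}$ for $j<n$, so that
$H^{2^{s+1}}=0$. Thus $H$ is not a unit.

\medskip\noindent{\sc Second case}: $n$ is divisible by eight. Let
$\zeta=\exp(\pi\sqrt{-1}/n)$, and choose $t$ with $t^{2n}\zeta^{n(n-1)}=4$. For
any signs $\epsilon_0,\dots,\epsilon_{n-1}$, the vector
$x=(t\epsilon_l\zeta^l)_{0\le l<n}$ satisfies $e_j(x^2)=0$ for $1\le j<n$, and
$e_n(x)^2=4$. So $\s_j\mapsto e_j(x)/2$ is a character.

Let $\chi$ be the character with all signs positive. Let $\chi'$ be the one with
$\epsilon_l=-1$ exactly for $n/8\le l<3n/8$. Summing geometric series gives
$$\frac{\chi'(H)}{\chi(H)}=1-\theta+\theta^3,$$
where $\theta=\zeta^{n/8}$ is a primitive $16$-th root of unity. Since $H$ is a
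unit, this number is a unit of $\ZZ[\theta]$. But $(-5)^8\equiv-1$ modulo $17$, so
$\theta\mapsto-5$ defines a ring homomorphism $\ZZ[\theta]\to\ZZ/17$. It sends our
number to $-119=-7\cdot17$, that is, to zero. This is a contradiction.

\medskip\noindent{\sc Third case}: $n=4$. The class $a=\s_{(4,3)}-\s_{(4,2,1)}$
satisfies $H\cup a=0$ and $\varphi_X(a)=1$. By Proposition \ref{inj}, $i^*$ is
injective modulo two in degrees less than eight. The ring $H^*(X;\ZZ)$ is
generated by $H$ and $\s_3$. Modulo two we have $\s_3^2=0$ and $\s_4=H^4$, and
$\Sq^2\s_3=\s_4$ by the formula $\Sq^{2l}\s_j=\binom jl\s_{j+l}$
\cite[\S 89]{EKM}.

Choose $y\in H^6(Z;\ZZ)$ with $i^*y=\s_3$. By injectivity, $y^2=0$ and
$\Sq^2y=H^4$ in $H^*(Z;\ZZ/2)$. The Cartan formula gives
$$H^8=(\Sq^2y)^2=\Sq^4(y^2)=0$$
in this ring. But in $QH(X)$ we have $H^8\equiv\s_4^2=1$ modulo two. This
contradicts Lemma \ref{two}.

\medskip
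The spaces for which we needed Steenrod squares, $G(2,n)$ with $n$ odd and
$OG(5,10)$, both have a dual variety of codimension at least two. For a relation
between this property and the invertibility of hyperplane classes, see Biran and
Jerby \cite{BJ}.

\subsection{The Cayley plane and the Freudenthal variety}

The cohomology has rank $27$ for $\OO\PP^2$ and $56$ for $E_7/P_7$. These numbers
are not divisible by $12$ and $18$ respectively. By (\ref{rank}), $H$ is not
invertible in $QH(X)\otimes\CC$, so there is a character $\chi$ with $\chi(H)=0$.

By a theorem of Chaput, Manivel and Perrin \cite[Theorem 3.3]{CMP},
multiplication by the point class permutes the Schubert basis of $QH(X)$. Hence
$\chi(\pt)\ne0$. Let $\ell$ be the class of a line. Since $N<2r$, we have
$$H*\ell=\pt+\varphi_X(\ell)$$
in $QH(X)$. The class $u=\varphi_X(\ell)$ lies in $E$, and its degree $N-r$ is $4$
or $9$. It satisfies $\chi(u)=-\chi(\pt)\ne0$ although $\chi(H)=0$, which
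contradicts Theorem \ref{div}.

Theorems \ref{noext} and \ref{main} are now proved. \qed

\section{Hypersurfaces in symplectic manifolds}

We record two consequences for a space $X$ in the table of Section 4. The first
one is a symplectic counterpart of the theorems of Fujita and Watanabe, for the
minimal polarization.

\begin{coro}
There is no closed symplectic manifold $(Z,\Omega)$ containing $(X,\omega)$ as a
symplectic hypersurface Poincar\'e dual to $[\Omega]$.
\end{coro}

\proof The class $[\Omega]$ would be integral, and the normal bundle would have
first Chern class $[\omega]=H$. So $Z$ would be an extension of $X$. \qed

\begin{coro}
The contact manifold $Y_X$ does not embed as a hypersurface of contact type in a
Stein manifold of complex dimension $N+1$.
\end{coro}

\proof Such a manifold has no homology in real dimension $2N+1$, so the
hypersurface would bound a compact domain. Since $H^1(Y_X;\RR)=0$, the Liouville
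form given near $Y_X$ extends to a global primitive of the symplectic form. By
Stokes' theorem the Liouville field points out of the domain, which is therefore
a Liouville filling. \qed

Among the remaining rational homogeneous spaces of Picard number one, the
symplectic Grassmannians $IG(2,2n)$ and the variety $F_4/P_4$ are hyperplane
sections of $G(2,2n)$ and of the Cayley plane. Their links are thus Stein
fillable. Are they the only others with a Liouville filling? We do not know the
answer for the adjoint varieties of types $D$ and $E$.

\end{document}
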